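\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tw}{\tilde\omega}
\newcommand{\tu}{\tilde u}
\newcommand{\tp}{\tilde\psi}

\title[Linear stability and nonlinear instability in 2D Euler]{Linearly Stable Shear Flows That Are\\ Nonlinearly Unstable in 2D Euler}
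\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth shear flows in a channel that are linearly stable for the 2D Euler equations, at every wavenumber, and yet unstable in the sense of Lyapunov. The perturbations are initially small in every Sobolev norm, and their growth is seen in the $L^2$ norm of the velocity. In the periodic channel this norm reaches a fixed size. In the infinite channel it becomes arbitrarily large.

The vorticity of these flows can be taken arbitrarily close to that of the Couette flow, both in the Lipschitz norm and in $H^s$, $s<3/2$. The proof uses plateaus of the vorticity to create three neutral waves in explosive resonance, and to keep their harmonics away from critical layers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

This paper concerns an ideal incompressible fluid between two parallel walls. The domain is the periodic channel $D_L=(\R/L\Z)\times(-1,1)$ or the infinite channel $D_\infty=\R\times(-1,1)$. The velocity $u$ is tangent to the walls, and the vorticity $\omega=\pa_yu_1-\pa_xu_2$ solves
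\begin{equation}\label{euler}
\pa_t\omega+u\cdot\nabla\omega=0,\qquad \dv u=0 .
\end{equation}
Every shear flow $(U(y),0)$ is stationary. We write a nearby solution as
\begin{equation}\label{BS}
\omega=U'(y)+w,\qquad u=(U(y),0)+\nabla^\perp\psi,\qquad \psi=-Gw,
\end{equation}
where $\nabla^\perp=(\pa_y,-\pa_x)$ and $G$ is the inverse of $-\Delta$ with Dirichlet conditions. It is classical that smooth data, compactly supported in the case of $D_\infty$, produce global smooth solutions. Dropping the quadratic terms gives
\begin{equation}\label{linear}
\pa_tw+U\pa_xw-U''\pa_x\psi=0 .
\end{equation}

Suppose that the solutions of \eqref{linear} are bounded in $L^2$ for all time. Must a small and smooth perturbation of the shear flow stay small under \eqref{euler}, at least in the energy norm? We show that the answer is no.

\subsection{Motivation and background}

Linearization has been the basic test of hydrodynamic stability since Kelvin and Rayleigh. For ideal fluids, one half of the test is well understood. An unstable eigenvalue produces nonlinear instability under very general assumptions, by the work of Friedlander, Strauss and Vishik \cite{FSV}, Grenier \cite{Gre}, Bardos, Guo and Strauss \cite{BGS}, Lin \cite{Lin}, and Lin and Zeng \cite{LZ2}. See \cite{AO} for vortex columns. For the other half, the passage from linear to nonlinear stability, no general result is available; see \cite{HMRW} and \cite[Section 1.1]{Gal}.

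The choice of norm matters here. Derivatives of the vorticity grow near essentially any steady state \cite{Koch,MSY}. This is filamentation, and it is already visible in \eqref{linear}. It occurs even for the Couette flow $U=y$, although in that case all the $L^p$ norms of $w$ are conserved. For the same reason, the echo cascades of Deng and Masmoudi \cite{DM} do not make $w$ grow in $L^2$. The question is therefore about the $L^2$ norm of the vorticity or of the velocity.

Two theories give a positive answer under additional hypotheses. Arnold's method \cite{Arn} applies when $(U-c)U''$ has one sign for some constant $c$, with a size restriction if that sign is negative. For monotone $U$, this allows $U''$ to change sign at most once. Nonlinear inviscid damping was proved by Bedrossian and Masmoudi \cite{BM} for the Couette flow. Ionescu and Jia \cite{IJ} and Masmoudi and Zhao \cite{MZ} extended it to monotone shear flows without eigenvalues, for Gevrey perturbations. Recent developments include \cite{GL,HIZ}.

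Outside these two settings, a negative answer has long been suspected. Cherry \cite{Che} found a linearly stable but unstable equilibrium for a Hamiltonian system with two degrees of freedom, caused by a resonance between modes of opposite energy. In fluids and plasmas, the corresponding mechanism is called an explosive resonance. See Cairns \cite{Cai}, Craik and Adam \cite{CA}, and Morrison \cite{Mor}; a related effect for Schr\"odinger equations is studied in \cite{KPS}. The fluid results are formal, and rest on truncated amplitude equations. To obtain Lyapunov instability, one has to follow a true solution from an arbitrarily small size to a fixed size, during a time inversely proportional to the initial size. Moreover, the phase speeds of the harmonics of the resonant waves form a dense set. For a smooth profile, some of them have critical layers, where the expansion breaks down. To our knowledge, no smooth steady solution of the 2D Euler equations was known to be linearly stable and nonlinearly unstable in the above sense.

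Our starting point is an idea of Castro and Lear \cite{CL}. They flatten a monotone vortex on a short interval, which opens a gap in the continuous spectrum of the linearized operator. The dispersion relation diverges logarithmically at the edges of the gap, and this forces a neutral mode to appear. They use the mode to rule out linear damping. Earlier constructions of neutral modes and travelling waves near the Couette flow are in \cite{LZ1,CL1}.

We use plateaus of the vorticity in two ways. First, the logarithmic divergence lets us place three neutral waves at prescribed wavenumbers and speeds, while keeping $U''$ as small as we wish. The signs of their momenta are prescribed as well, so we can make them resonate explosively. Second, we flatten the vorticity around the speeds of their harmonics, up to a large order $N$. This gives an approximate solution that grows like $1/|t|$ for $t<0$, with an error $O(|t|^{-N})$. The difference with a true solution can be amplified by a power $K$ of time. The main point is that $K$ does not depend on $N$, so the number of plateaus can be chosen last.

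Several other ingredients are borrowed. Flattening a profile around rational resonances has been proposed for plasma equilibria, see \cite{KH}. The quadratic invariant of Section \ref{s:linear} is of the type studied in \cite{Bar,HMH}. Its nonlinear version in Section \ref{s:diff} is a modulated energy, in the spirit of \cite{Arn,MP,Bre}. High order approximate solutions are used as in \cite{Gre}, and the construction from infinite time follows \cite{Mer}.

\subsection{Statement of the main result}

Our main theorem is the following.

\begin{theorem}\label{mainthm}
Let $\e>0$ and $0<s<3/2$. There exist $U\in C^\infty([-1,1])$ with
\[
\|U-y\|_{C^2}+\|U'-1\|_{H^s}\le\e,
\]
and positive constants $a,\sigma_0,C_0,C_1,\dots$, with the following properties.
\begin{enumerate}[(a)]
\item \emph{(Linear stability.)} On $D_L$, for every $L\in(0,\infty]$, the solutions of \eqref{linear} satisfy
\[
\sup_{t\in\R}\|w(t)\|_{L^2}\le C_0\|w(0)\|_{L^2_xH^2_y}.
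\]
Moreover, \eqref{linear} generates a bounded group on the space $\{w:\int|w|^2/|U''|<\infty\}$, and a group of at most linear growth on $L^2$.
\item \emph{(Instability in the periodic channel.)} For each $0<\sigma<\sigma_0$ there are a smooth solution of \eqref{euler} on $D_{2\pi}$, with $\omega(0)$ equimeasurable with $U'$, and a time $0<T\le1/\sigma$, such that
\[
\|w(0)\|_{C^n}\le C_n\sigma\quad\text{for all }n\ge0,\qquad \|u_2(T)\|_{L^2}\ge a .
\]
\item \emph{(Instability in the infinite channel.)} For each $0<\sigma<\sigma_0$ there are a smooth solution of \eqref{euler} on $D_\infty$, with $w(0)$ compactly supported, and a time $0<T\le1/\sigma^2$, such that
\[
\|w(0)\|_{H^n}\le C_n\sigma\quad\text{for all }n\ge0,\qquad \|u_2(T)\|_{L^2}\ge a/\sigma .
\]
\item \emph{(An orbit leaving the shear flow.)} There is a solution of \eqref{euler} on $D_{2\pi}$, with Lipschitz vorticity, such that for all sufficiently negative $t$
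\[
\|w(t)\|_{L^\infty}\le C_0/|t|,\qquad \|u_2(t)\|_{L^2}\ge a/|t| .
\]
\end{enumerate}
\end{theorem}

The phenomenon does not require the values of $U''$ to be finely tuned.

\begin{theorem}\label{openthm}
The profile $U$ can be chosen so that the following holds. Let $V$ be smooth and sufficiently close to $U$ in $C^2$, with $\supp V''\subset\supp U''$ and $V''U''\ge0$. Then $V$ satisfies (a) and (c). It also satisfies (b) and (d), with $2\pi$ replaced by a nearby period.
\end{theorem}

\begin{remark}
Shear flows have $u_2=0$. Thus the solutions in (b) and (c) move away from the set of all shear flows, and the instability is not a drift along a family of such equilibria. The constant $a$ depends on $U$.
\end{remark}

\begin{remark}
The function $U''$ changes sign exactly twice. This is the first sign pattern beyond the reach of Arnold's method. The linearized operator has neutral eigenvalues, so \cite{IJ,MZ} do not apply. We do not know whether a linearly stable shear flow without any neutral mode can be unstable in the sense of (b).
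\end{remark}

\begin{remark}
The reflection $(t,x)\mapsto(-t,-x)$ turns (d) into a solution whose vorticity converges uniformly to $U'$ as $t\to+\infty$. Its vertical velocity decays exactly like $1/t$, in contrast with the rate $1/t^2$ of inviscid damping.
\end{remark}

\section{Analyzing equation \eqref{linear}}\label{s:linear}

From now on we write
\[
g:=U'',\qquad S:=\supp g,\qquad p(c):=c^2-\tfrac1{16}.
\]

\begin{definition}
A profile $U\in C^\infty([-1,1])$ is \emph{admissible} if
\begin{equation}\label{adm}
\|U-y\|_{C^2}\le\e_0,\qquad S\subset(-1,1),\qquad g\,p(U)\ge\tfrac1{32}|g| .
\end{equation}
\end{definition}

Here $\e_0$ is a small absolute constant, fixed by the proofs below. The letter $C$ denotes absolute constants. Constants that depend on the profile are written $C_U$.

For $k\in\R$, let $G_k$ be the inverse of $k^2-\pa_y^2$ with Dirichlet conditions. It satisfies
\[
\|G_kf\|_{H^2}+|k|\|G_kf\|_{L^2}\le C\|f\|_{L^2}.
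\]
For $k\ne0$, its kernel is
\begin{equation}\label{green}
G_k(y,z)=\frac{\sinh\big(k(1+\min(y,z))\big)\,\sinh\big(k(1-\max(y,z))\big)}{k\sinh 2k}\in\Big[0,\frac1{2|k|}\Big].
\end{equation}
If $w=-g\eta$, then $\eta$ is the vertical displacement of the level lines of the vorticity. At wavenumber $k$, equation \eqref{linear} becomes
\[
\pa_t\eta+ikA_k\eta=0,\qquad A_k\eta:=U\eta+G_k(g\eta).
\]

\subsection{A conserved quadratic form}

\begin{proposition}\label{p:linear}
Every admissible profile satisfies part (a) of Theorem \ref{mainthm}.
\end{proposition}

\begin{proof}
By Plancherel's theorem, it suffices to prove the bounds at each wavenumber, uniformly in $k$. Let $\|\eta\|_g^2=\int|g||\eta|^2dy$. The operator $A_k$ is bounded for this norm, and it is symmetric for the indefinite form $[\eta_1,\eta_2]=\int g\eta_1\bar\eta_2\,dy$. Hence $e^{-iktA_k}$ conserves
\[
[p(A_k)\eta,\eta]=\int g\,p(U)|\eta|^2+2\operatorname{Re}\int Ug\eta\,\bar\psi+\int g|\psi|^2,\qquad\psi=G_k(g\eta).
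\]
Since $\|g\eta\|_{L^2}^2\le\e_0\|\eta\|_g^2$, the last two terms are bounded by $C\e_0\|\eta\|_g^2$. By \eqref{adm}, the form is equivalent to $\|\eta\|_g^2$. Thus $e^{-iktA_k}$ is bounded uniformly in $k$ and $t$, which is the assertion about the weighted space.

For general data, write $w=e^{-iktU}w_0-g\eta$. Then
\[
\pa_t\eta+ikA_k\eta=ikG_k(e^{-iktU}w_0),\qquad\eta(0)=0 .
\]
Duhamel's formula gives
\begin{equation}\label{duh}
\|w(t)\|_{L^2}\le\|w_0\|_{L^2}+C\int_{-|t|}^{|t|}|k|\,\|G_k(e^{-ikt'U}w_0)\|_{L^2}\,dt'.
\end{equation}
The integrand is at most $C\|w_0\|_{L^2}$, which proves the linear growth bound. Next, let $f\in L^2$. The function $w_0G_kf$ vanishes at $y=\pm1$. Two integrations by parts therefore give
\[
\Big|\int e^{-iktU}w_0\,G_kf\,dy\Big|\le\frac{C_U}{1+k^2t^2}\|w_0\|_{H^2}\|f\|_{L^2}.
\]
By duality, the integral in \eqref{duh} is at most $C_U\|w_0\|_{H^2}$.
\end{proof}

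\subsection{Neutral modes in the gaps}

Let $k\ne0$, and let $c$ be a real number outside $U(S)$. Set
\[
T_{k,c}\psi:=G_k\Big(\frac{g\,\psi}{c-U}\Big).
\]
We equip $H^1_0(-1,1)$ with the norm $\|\psi\|_k^2=\int|\psi'|^2+k^2|\psi|^2$. Then $T_{k,c}$ is compact and self-adjoint, with quadratic form $\int g|\psi|^2/(c-U)$. We call the pair $(k,c)$ \emph{neutral} if $1$ is an eigenvalue of $T_{k,c}$. The eigenfunction solves Rayleigh's equation with Dirichlet conditions, so it is smooth and unique up to a factor.

\begin{lemma}\label{l:solve}
Let $f\in C^\infty([-1,1])$. If $(k,c)$ is neutral, with real eigenfunction $\psi_*$, assume that $\int gf\psi_*/(c-U)\,dy=0$. Then $(A_k-c)\eta=f$ has a smooth solution on the set $\{U\ne c\}$, which contains $S$.
\end{lemma}

\begin{proof}
By the Fredholm alternative, there is $\psi\in H^1_0$ with $(1-T_{k,c})\psi=-T_{k,c}f$, and $\psi$ is smooth. Take $\eta=(\psi-f)/(c-U)$.
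\end{proof}

\subsection{Explosive triads}

Let $\kappa\in[1/2,2]$ and $c_1,c_2\in[-1,1]$. For $\ell\in\Z^2$, put $|\ell|=\max(|\ell_1|,|\ell_2|)$ and
\[
\theta_\ell:=\kappa\ell_1(x-c_1t)+\kappa\ell_2(x-c_2t),\qquad k_\ell:=\kappa(\ell_1+\ell_2),\qquad c_\ell:=\frac{\ell_1c_1+\ell_2c_2}{\ell_1+\ell_2}.
\]
The speed $c_\ell$ is defined when $k_\ell\neq0$, and then $\theta_\ell=k_\ell(x-c_\ell t)$. We single out
\[
\ell^1=(1,0),\qquad\ell^2=(0,1),\qquad\ell^3=(-1,-1),
\]
and write $\theta_j,k_j,c_j$ for the corresponding quantities. Thus $\theta_1+\theta_2+\theta_3=0$ and $c_3=(c_1+c_2)/2$. Given $j\in\{1,2,3\}$, we denote the two other indices by $j'$ and $j''$.

\begin{definition}\label{d:triad}
An admissible profile has an \emph{explosive triad of order $N$ and size $M$} if $\kappa,c_1,c_2$ can be chosen so that the following hold.
\begin{enumerate}[(T1)]
\item If $|\ell|\le N$ and $k_\ell\ne0$, then $c_\ell\notin U(S)$. Among these $\ell$, the pair $(k_\ell,c_\ell)$ is neutral exactly when $\ell\in\{\pm\ell^1,\pm\ell^2,\pm\ell^3\}$.
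\item We have $\dist(c_j,U(S))\ge1/M$. There are real eigenfunctions $\psi_j$ for $(k_j,c_j)$, with $\|\psi_j\|_{L^\infty}\le1$, such that
\[
k_j\nu_j>0\quad(j=1,2,3),\qquad\cI\le-1/M .
\]
Here $\zeta_j:=\psi_j/(c_j-U)$, $\nu_j:=\int g\zeta_j^2\,dy$, and
\begin{equation}\label{defI}
\cI:=\int g\,\big(U'\zeta_1\zeta_2\zeta_3+\psi_1'\zeta_2\zeta_3+\zeta_1\psi_2'\zeta_3+\zeta_1\zeta_2\psi_3'\big)\,dy .
\end{equation}
\end{enumerate}
\end{definition}

The number $\nu_j$ measures the momentum of the $j$-th wave, and $\cI$ is the interaction coefficient.

\section{The profile function}

In this section we produce triads of arbitrarily high order and of a fixed size.

\begin{proposition}\label{p:profile}
There is $\delta_0>0$ with the following property. For every $0<\delta<\delta_0$ and every $N\ge1$, there is an admissible profile with an explosive triad of order $N$ and size $1/\delta$, with $\kappa=1$. It satisfies $|p(U)|\ge3/64$ on $S$ and, for each $0<s<3/2$,
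\begin{equation}\label{close}
\|U-y\|_{C^2}+\|U'-1\|_{H^s}\le\frac{C(s)}{\log(1/\delta)} .
\end{equation}
\end{proposition}

All constants and limits in this section are uniform in $N$.

\subsection{Three layers and their plateaus}

We fix
\[
(k_1,k_2,k_3)=(1,1,-2),\qquad(c_1,c_2,c_3)=(-\tfrac12,\tfrac12,0),\qquad(s_1,s_2,s_3)=(1,1,-1).
\]
Then every speed $c_\ell$ has the form $n/(2k)$, with $n\in\Z$ and $k=|k_\ell|\le2|\ell|$. Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
\[
b_\delta(d):=\vartheta(d/\delta)\big(1-\vartheta(16d)\big),\qquad
\chi_N(c):=\prod_{k=1}^{2N}\ \prod_{\substack{|n|\le2k\\ n\ne0,\pm k}}\vartheta\Big(2\cdot4^k\Big|c-\frac n{2k}\Big|\Big).
\]
The function $b_\delta$ is supported in $[\delta,1/8]$ and equals $1$ on $[2\delta,1/16]$. The factor of $\chi_N$ with indices $(k,n)$ vanishes within distance $4^{-k}/2$ of $n/(2k)$. It equals $1$ beyond distance $4^{-k}$.

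Let $\Lambda=\log(1/\delta)$ and $\gamma_j=G_{k_j}(c_j,c_j)$. For $\lambda$ in the box $\mathcal K=\prod_j[1/(2\gamma_j),2/\gamma_j]$, put
\[
\Gamma(c):=\frac{\chi_N(c)}{\Lambda}\sum_{j=1}^3s_j\lambda_j\,b_\delta\big(s_j(c_j-c)\big).
\]
We define the profile by
\[
U''=\Gamma(U),\qquad U(0)=0,\qquad U'(0)=1 .
\]
Then $\|U-y\|_{C^2}\le C/\Lambda$ and $U(S)=\supp\Gamma$. The set $S$ is the union of three layers $S_j$, with
\[
\delta\le s_j(c_j-U)\le\tfrac18\quad\text{on }S_j .
\]
On $S_j$ we have $s_jg\ge0$ and $s_jp(U)\ge3/64$. Hence $U$ is admissible when $\delta$ is small.

To complete the proof of \eqref{close}, note that $b_\delta$ has total variation $2$. For $0<|h|\le1$ it follows that
\[
\|\Gamma(\cdot+h)-\Gamma\|_{L^2}^2\le\frac C{\Lambda^2}\Big(|h|+\sum_{k\ge1}k\min(|h|,4^{-k})\Big)\le\frac C{\Lambda^2}|h|\log^2\frac2{|h|}.
\]
Thus $\|\Gamma\|_{H^{s'}}\le C(s')/\Lambda$ for $0\le s'<1/2$. The same bound holds for $g=\Gamma\circ U$, because $U$ is bi-Lipschitz.

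\subsection{The logarithmic divergence}

Consider the measures
\[
dm_j:=\frac{g}{c_j-U}\,dy .
\]
Although $g$ is small, they have mass of order one. The reason is that $c_j$ is very close to the edge of a plateau.

\begin{lemma}\label{l:mass}
The measure $m_j$ is nonnegative on $S_j$, and its total variation on $S\setminus S_j$ is $O(1/\Lambda)$. Moreover,
\begin{equation}\label{mass}
m_j(S_j)=\lambda_j+O(1/\Lambda),\qquad\int_{S_j}|y-c_j|\,dm_j=O(1/\Lambda).
\end{equation}
\end{lemma}

\begin{proof}
On the other two layers we have $|c_j-U|\ge3/8$. On $S_j$ we use the variable $d=s_j(c_j-U)$, in which
\[
dm_j=\frac{\lambda_j}{\Lambda}\,\frac{\chi_N(c_j-s_jd)}{U'}\,\frac{b_\delta(d)}{d}\,dd .
\]
Here $U'=1+O(1/\Lambda)$ and $\int b_\delta(d)\,d^{-1}dd=\Lambda+O(1)$. Each point $n/(2k)$ that appears in $\chi_N$ is at distance at least $1/(2k)$ from $c_j$, and $4^{-k}\le1/(4k)$. Therefore
\[
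\int\frac{1-\chi_N(c)}{|c-c_j|}\,dc\le\sum_{k\ge1}(4k+1)\cdot2\cdot4^{-k}\cdot4k\le C .
\]
This proves the first estimate in \eqref{mass}. The second follows from $|y-c_j|\le d+C/\Lambda$.
\end{proof}

\subsection{Proof of Proposition \ref{p:profile}}

\emph{Step 1: the three neutral modes.} The space $H^1$ is an algebra, and it embeds in $C^{1/2}$. By Lemma \ref{l:mass} and the Cauchy--Schwarz inequality,
\[
\Big|\int\psi\bar\phi\,dm_j-\lambda_j\psi(c_j)\bar\phi(c_j)\Big|\le C\Lambda^{-1/2}\|\psi\|_{H^1}\|\phi\|_{H^1}.
\]
Hence $T_{k_j,c_j}$ differs by $O(\Lambda^{-1/2})$, in operator norm, from the rank one operator
\[
\psi\mapsto\lambda_j\psi(c_j)\,G_{k_j}(\cdot,c_j).
\]
The largest eigenvalue $\mu_j(\lambda)$ of $T_{k_j,c_j}$ is continuous in $\lambda$, and it equals $\lambda_j\gamma_j+O(\Lambda^{-1/2})$. For small $\delta$, the map
\[
\lambda\mapsto\Big(\lambda_j+\frac{1-\mu_j(\lambda)}{\gamma_j}\Big)_{j=1,2,3}
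\]
therefore sends $\mathcal K$ into itself. Let $\lambda$ be a fixed point, given by Brouwer's theorem. Then $\mu_j=1$ for each $j$, so the three pairs $(k_j,c_j)$ are neutral. We can normalize the real eigenfunctions so that, as $\delta\to0$,
\begin{equation}\label{limits}
\lambda_j\gamma_j\to1,\qquad\psi_j\to\psi_j^0:=G_{k_j}(\cdot,c_j)\quad\text{in }H^1 .
\end{equation}
By \eqref{green}, we have $\|\psi_j\|_{L^\infty}\le3/4$ for small $\delta$.

\emph{Step 2: the harmonics are not neutral.} Let $|\ell|\le N$ and $k=|k_\ell|\ne0$. Suppose first that $c_\ell=c_j$ for some $j$. Then $\ell$ is an integer multiple of $\ell^j$. If $\ell\neq\pm\ell^j$, then $k>|k_j|$, and for $\psi\ne0$
\[
\int|\psi|^2dm_j\le\mu_j\|\psi\|_{k_j}^2<\|\psi\|_k^2 .
\]
So $(k_\ell,c_\ell)$ is not neutral.

In all other cases $\dist(c_\ell,\supp\Gamma)\ge4^{-k}/2$, by the definition of $\chi_N$. Using \eqref{green}, we get
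\[
\|T_{k,c_\ell}\|_{L^\infty\to L^\infty}\le\frac1{2k}\int\frac{|g|}{|c_\ell-U|}\,dy\le\frac1{2k}\cdot\frac{Ck}{\Lambda}<1 .
\]
This proves (T1).

\emph{Step 3: the signs of the momenta.} Since $g\zeta_j\,dy=\psi_j\,dm_j$, Lemma \ref{l:mass} and \eqref{limits} give $\int_{S_j}g\zeta_j\,dy\to1$. By the Cauchy--Schwarz inequality,
\[
s_j\nu_j\ge\frac{\big(\int_{S_j}g\zeta_j\,dy\big)^2}{\|g\|_{L^1}}-\frac C\Lambda\ge\frac\Lambda C-\frac C\Lambda>0 .
\]
As $s_j$ is the sign of $k_j$, we obtain $k_j\nu_j>0$.

\emph{Step 4: the interaction coefficient.} We have
\[
\psi_j''=k_j^2\psi_j-\frac{g\,\psi_j}{c_j-U}.
\]
By Lemma \ref{l:mass}, $\psi_j''$ is bounded in $L^1$, so $\psi_j'$ is bounded. The same equation and \eqref{limits} show that $\psi_{j'}\to\psi^0_{j'}$ in $C^2([c_j-\frac16,c_j+\frac16])$, and likewise for $j''$. This interval contains $S_j$. On $S_j$, the term $g\psi_j'\zeta_{j'}\zeta_{j''}$ of \eqref{defI} is $O(1/\Lambda)$. Hence
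\[
\cI=\sum_{j=1}^3\int_{S_j}\psi_j\big(U'\zeta_{j'}\zeta_{j''}+\psi_{j'}'\zeta_{j''}+\zeta_{j'}\psi_{j''}'\big)\,dm_j+O(1/\Lambda).
\]
Put $\zeta_j^0=\psi_j^0/(c_j-y)$. By \eqref{mass} and \eqref{limits}, $\cI$ converges as $\delta\to0$ to
\begin{equation}\label{I0}
\cI_0:=\sum_{j=1}^3\Big(\zeta^0_{j'}\zeta^0_{j''}+(\psi^0_{j'})'\zeta^0_{j''}+\zeta^0_{j'}(\psi^0_{j''})'\Big)(c_j).
\end{equation}
We check in the Appendix that $\cI_0<-1/20$. Finally, $\dist(c_j,U(S))\ge\delta$ by construction. So (T2) holds with $M=1/\delta$. \qed

\section{The approximate solution}

In this section and the next, $U$ is an admissible profile with an explosive triad of order $N\ge2$ and size $M$. We work on $D_L$ with $L=2\pi/\kappa$, for negative times, and we write
\[
\tau:=-t .
\]
The approximate vorticity will have the form $\omega_{\rm a}=U'(Y)$, where the function $Y(t,x,y)$ labels the level lines. Let $w_{\rm a}=\omega_{\rm a}-U'$, and let $u_{\rm a}$ be the velocity given by \eqref{BS}. The error is measured by
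\[
r:=\pa_tY+u_{\rm a}\cdot\nabla Y .
\]

\begin{proposition}\label{p:approx}
There are a neighborhood $S'$ of $S$, numbers $\tau_1,a_1>0$, and a smooth function $Y$ with values in $[-1,1]$, such that for $\tau\ge\tau_1$:
\begin{enumerate}[(i)]
\item $\|Y-y\|_{C^1}+\|u_{\rm a}-(U,0)\|_{C^1}+\|r\|_{C^1}\le M_1/\tau$, where $M_1$ depends only on $M$;
\item $|r|+|\nabla r|\le C_U\tau^{-N}$ at the points where $Y\in S'$;
\item $\|Y-y\|_{C^n}\le C_{U,n}/\tau$ for all $n$, and $\|(u_{\rm a})_2\|_{L^2}\ge2a_1/\tau$;
\item $\omega_{\rm a}(t)$ is equimeasurable with $U'$.
\end{enumerate}
\end{proposition}

\subsection{The equation for the level lines}

Let $\eta(t,x,y)$ be smooth, small in $C^1$, and zero on the walls. Define $Y$ by
\[
Y\big(t,x,y+\eta(t,x,y)\big)=y .
\]
Let $\Psi=\int_0^yU-Gw_{\rm a}$ be the stream function of $u_{\rm a}$. The chain rule gives
\begin{equation}\label{rN}
r(t,x,y+\eta)=-\frac{\cN(\eta)}{1+\pa_y\eta},\qquad\cN(\eta):=\pa_t\eta+\pa_x\big[\Psi(t,x,y+\eta)\big].
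\end{equation}
For fixed $t$ and $x$, the measure $\pa_y\omega_{\rm a}\,dy$ is the image of $g\,dy$ under $y\mapsto y+\eta$. Testing against a smooth function, we find that the Taylor series of $w_{\rm a}$ in $\eta$ is
\[
\sum_{n\ge1}\frac{(-1)^n}{n!}\,\pa_y^{n-1}(g\eta^n).
\]
Consequently $\cN$ has the Taylor series
\[
\cL\eta+\pa_x\sum_{n\ge2}F_n(\eta,\dots,\eta),\qquad\cL\eta:=\pa_t\eta+\pa_x\big(U\eta+G(g\eta)\big).
\]
The $F_n$ are real symmetric multilinear maps on $C^\infty(\overline{D_L})$ that commute with translations in $x$. The first of them is
\begin{equation}\label{F2}
F_2(\eta,\eta)=\tfrac12U'\eta^2+\eta\,\pa_yG(g\eta)-\tfrac12G\pa_y(g\eta^2).
\end{equation}
Since $U$ is smooth, Taylor's formula applies in every $C^n$ norm. The remainders are controlled by higher norms of $\eta$, with constants that depend on $U$.

\subsection{The ansatz}

Let $\mathcal X_m$ be the space of real sums
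\[
f=\sum_{|\ell|\le m,\ k_\ell\ne0}f_\ell(X,y)\,e^{i\theta_\ell},
\]
where each $f_\ell$ is a polynomial in $X$ with coefficients in $C^\infty([-1,1])$. We look for
\begin{equation}\label{ansatz}
\eta=\sum_{m=1}^N\tau^{-m}\eta^{(m)}\big|_{X=\log\tau},\qquad\eta^{(m)}\in\mathcal X_m .
\end{equation}
We let $\cL$ act on $\mathcal X_m$ with $X$ frozen, so that it maps $f_\ell$ to $ik_\ell(A_{k_\ell}-c_\ell)f_\ell$. For $m\le N$, the coefficient of $\tau^{-m}$ in $\cN(\eta)$ is $\cL\eta^{(m)}+E_m$. Here $E_1=0$ and, for $m\geq2$,
\begin{equation}\label{Em}
E_m=(m-1-\pa_X)\eta^{(m-1)}+\pa_x\sum_{n\ge2}\ \sum_{m_1+\dots+m_n=m}F_n\big(\eta^{(m_1)},\dots,\eta^{(m_n)}\big).
\end{equation}
The derivative $\pa_x$ removes the terms with $k_\ell=0$, so $E_m\in\mathcal X_m$.

Define
\[
\eta_j:=\vartheta\big(4M|U-c_j|\big)\,\zeta_j .
\]
This function is smooth, vanishes on the walls, and equals $\zeta_j$ near $S$. In particular $G_{k_j}(g\eta_j)=\psi_j$. Choose a neighborhood $S'$ of $S$ on which $\eta_j=\zeta_j$ for all $j$. By (T1), we can take it so small that its closure avoids the walls and the points where $U=c_\ell$ with $|\ell|\le N$.

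Let $f\in\mathcal X_m$ with $m\le N$. Apply Lemma \ref{l:solve} to each coefficient and multiply by a cutoff equal to $1$ on $S'$. We conclude that $\cL\eta=f$ can be solved on $S'$, by some $\eta\in\mathcal X_m$ vanishing on the walls, provided that
\begin{equation}\label{solv}
\Pi_jf:=\int g\,\zeta_j\,f_{\ell^j}\,dy=0,\qquad j=1,2,3 .
\end{equation}

\subsection{The leading term}

We take
\[
\eta^{(1)}=\sum_{j=1}^3z_j\eta_je^{i\theta_j}+\text{c.c.},
\]
with constants $z_j\in\mathbb C$. Then $\cL\eta^{(1)}=0$ on $S'$. The only way to write $\ell^j$ as a sum of two of the vectors $\pm\ell^i$ is $-\ell^{j'}-\ell^{j''}$. By \eqref{F2}, the coefficient of $e^{i\theta_j}$ in $F_2(\eta^{(1)},\eta^{(1)})$ is therefore
\[
\bar z_{j'}\bar z_{j''}\Big(U'\eta_{j'}\eta_{j''}+\eta_{j'}\psi_{j''}'+\eta_{j''}\psi_{j'}'-G_{k_j}\pa_y(g\eta_{j'}\eta_{j''})\Big).
\]
We pair it with $g\zeta_j$, use $G_{k_j}(g\zeta_j)=\psi_j$, and integrate the last term by parts. The result is
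\[
\Pi_jE_2=\nu_j\big(z_j+i\beta_j\bar z_{j'}\bar z_{j''}\big),\qquad\beta_j:=\frac{k_j\cI}{\nu_j}.
\]
By (T2), the three numbers $\beta_j$ are negative. This is where the explosive character of the triad is used. The choice
\[
z_j=-i\,(\beta_{j'}\beta_{j''})^{-1/2}
\]
makes $\Pi_jE_2=0$ for all $j$, and so we can solve for $\eta^{(2)}$.

\subsection{Proof of Proposition \ref{p:approx}}

Let $3\le m\le N$, and suppose that the equations of order less than $m$ have been solved on $S'$. We may add to $\eta^{(m-1)}$ the term
\[
\sum_jq_j(X)\eta_je^{i\theta_j}+\text{c.c.},
\]
with arbitrary polynomials $q_j$, without affecting those equations. Since $m\ge3$, the expression \eqref{Em} is affine in $\eta^{(m-1)}$. Its linear part involves only $\eta^{(1)}$, which does not depend on $X$. Therefore $\Pi_jE_m$ changes by $-\nu_jq_j'+(\mathsf Bq)_j$, where $\mathsf B$ is a constant real-linear map of $\mathbb C^3$. A linear differential system with constant coefficients and polynomial right-hand side has a polynomial solution. So we can achieve \eqref{solv} for $E_m$, and then solve for $\eta^{(m)}$.

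With this choice of \eqref{ansatz}, $\cN(\eta)$ and its first derivatives are $O(\tau^{-N-1})$ on $S'$, up to a power of $\log\tau$. Together with \eqref{rN}, this gives (ii).

Let $\psi^{(1)}=\sum_jz_j\psi_je^{i\theta_j}+\text{c.c.}$ In every $C^n$ norm, on the whole channel, we have
\begin{gather*}
Y-y=-\tau^{-1}\eta^{(1)}+O(\tau^{-3/2}),\qquad r=-\tau^{-1}\cL\eta^{(1)}+O(\tau^{-3/2}),\\
u_{\rm a}-(U,0)=\tau^{-1}\nabla^\perp\psi^{(1)}+O(\tau^{-3/2}),
\end{gather*}
with remainders that depend on $U$ and $N$. The leading terms, on the other hand, are controlled by $M$ alone. Indeed, (T2) gives $|\nu_j|\le M^2$, and hence $|z_j|\le2M^3$. Rayleigh's equation gives $\|\psi_j\|_{C^2}\le CM$. It follows that
\[
\|\eta^{(1)}\|_{C^1}+\|\cL\eta^{(1)}\|_{C^1}+\|\psi^{(1)}\|_{C^2}\le C(M).
\]
This proves (i), once $\tau_1$ is large enough in terms of $U$ and $N$.

The same expansions give (iii), because the Fourier coefficient of $\psi^{(1)}$ at wavenumber $k_3$ has constant nonzero norm. Finally, $\eta$ has zero mean in $x$. So the sets $\{Y<y_0\}$ and $\{y<y_0\}$ have the same area for every $y_0$, which proves (iv). \qed

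\section{Estimates of the difference}\label{s:diff}

Given $t_0<-\tau_1$, let $\omega$ be the smooth solution of \eqref{euler} with $\omega(t_0)=\omega_{\rm a}(t_0)$. Set
\[
\tw:=\omega-\omega_{\rm a},\qquad\tp:=-G\tw,\qquad\tu:=u-u_{\rm a}=\nabla^\perp\tp .
\]

\begin{proposition}\label{p:diff}
For every $M$ there is $N(M)$ such that the following holds when $N\ge N(M)$. There is $\tau_*\ge\tau_1$, independent of $t_0$, such that for $t_0\le t\le-\tau_*$
\[
\|\tw(t)\|_{L^\infty}\le C_U\tau^{-2},\qquad\|\nabla\omega(t)\|_{L^\infty}\le1,\qquad\|u_2(t)\|_{L^2}\ge a_1/\tau .
\]
\end{proposition}

\subsection{A modulated energy}

Write $D_t=\pa_t+u\cdot\nabla$. Let $Z$ solve $D_tZ=0$ with $Z(t_0)=Y(t_0)$, so that $\omega=U'(Z)$. We define
\[
h:=\int_Y^Zg(y')\,p(U(y'))\,(y'-Y)\,dy',\qquad B:=\int\Big(-U\tw\tp+\tfrac12g\tp^2\Big),\qquad\cE:=\int h+B .
\]
To leading order, $\cE$ is one half of the invariant in Proposition \ref{p:linear}. The next lemma uses no derivative of $g$. For this reason its leading constant does not depend on the number of plateaus.

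\begin{lemma}\label{l:energy}
For $\tau\ge\max(\tau_1,2M_1)$ we have $\|\tw\|_{L^2}^2\le C\cE$ and
\[
\frac{d\cE}{dt}\le C\Big(\frac{M_1}\tau+\|\tu\|_{L^\infty}\Big)\cE+C_U\tau^{-N}\cE^{1/2}.
\]
\end{lemma}

\begin{proof}
Introduce
\[
\mathfrak m:=\Big|\int_Y^Z|g|\,dy'\Big|,\qquad h_0:=\int_Y^Z|g(y')|\,(y'-Y)\,dy'\ge0,\qquad H:=\int h_0 .
\]
By \eqref{adm}, we have $h_0/32\le h\le Ch_0$. For a given value of $\mathfrak m$, the quantity $h_0$ is smallest when the mass of $|g|$ is packed next to $Y$. Also, $|y'-Y|\ge\dist(Y,S)$ whenever $g(y')\neq0$. These two observations give
\begin{equation}\label{hbounds}
|\tw|^2\le\mathfrak m^2\le2\e_0h_0,\qquad\mathfrak m\,\dist(Y,S)\le h_0 .
\end{equation}
Thus $|B|\le C\|\tw\|_{L^2}^2\le C\e_0H$. If $\e_0$ is small, $\cE$ is comparable to $H$, and the first assertion follows.

\emph{The term $\int h$.} Since $D_tZ=0$ and $D_tY=r+\tu\cdot\nabla Y$, we have
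\[
D_th=-\Phi\,\big(r+\tu\cdot\nabla Y\big),\qquad\Phi:=\int_Y^Zg\,p(U)\,dy' .
\]
The function $p(U)$ is Lipschitz, so
\[
|\Phi|\le C\mathfrak m,\qquad|\Phi-p(U(Y))\tw|\le Ch_0 .
\]
We have $\pa_yY\ge1/2$. Moving vertically to a point where $Y\in S$, we deduce from (i) and (ii) of Proposition \ref{p:approx} that
\[
|r|\le C_U\tau^{-N}+\frac{2M_1}\tau\dist(Y,S).
\]
Combining this with \eqref{hbounds} gives
\[
\int|\Phi\,r|\le C_U\tau^{-N}H^{1/2}+\frac{CM_1}{\tau}H .
\]
In the other term we replace $\Phi$ by $p(U(Y))\tw$, at a cost $C\|\tu\|_{L^\infty}H$. We then replace $Y$ by $y$. This costs $CM_1H/\tau$, because $\|\tu\|_{L^2}\le C\|\tw\|_{L^2}$. Hence
\begin{equation}\label{dh}
\frac d{dt}\int h=\int p(U)\,\tw\,\pa_x\tp+\mathcal R_1,
\end{equation}
where
\[
|\mathcal R_1|\le C\Big(\frac{M_1}\tau+\|\tu\|_{L^\infty}\Big)H+C_U\tau^{-N}H^{1/2}.
\]

\emph{The term $B$.} Put $v=u-(U,0)$ and $f=U\tw-g\tp$. The difference satisfies
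\[
\pa_t\tw+\pa_xf=-\dv\big(v\,\tw+\tu\,w_{\rm a}\big)-g(Y)\,r .
\]
The $L^2$ gradient of $B$ with respect to $\tw$ is $\varphi=-U\tp+Gf$. It vanishes on the walls and satisfies $\|\varphi\|_{H^1}\le C\|\tw\|_{L^2}$. Therefore
\[
\frac{dB}{dt}=\int f\,\pa_x\varphi+\int\nabla\varphi\cdot\big(v\,\tw+\tu\,w_{\rm a}\big)-\int\varphi\,g(Y)\,r .
\]
Since $\int f\,\pa_xGf=0$ and $\int Ug\,\tp\,\pa_x\tp=0$, the first integral equals $-\int U^2\tw\,\pa_x\tp$. For the other two integrals we use
\[
\|v\|_{L^\infty}\le\frac{M_1}\tau+\|\tu\|_{L^\infty},\qquad\|w_{\rm a}\|_{L^\infty}\le\frac{M_1}\tau,\qquad|g(Y)r|\le C_U\tau^{-N}.
\]
This yields
\begin{equation}\label{dB}
\frac{dB}{dt}=-\int U^2\,\tw\,\pa_x\tp+\mathcal R_2,
\end{equation}
where $\mathcal R_2$ obeys the same bound as $\mathcal R_1$. The main terms of \eqref{dh} and \eqref{dB} add up to $-\frac1{16}\int\Delta\tp\,\pa_x\tp$, which is zero.
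\end{proof}

\subsection{Proof of Proposition \ref{p:diff}}

We will use the following form of Gronwall's inequality. Suppose that $\phi\ge0$, $\phi(t_0)=0$ and $b\ge K+2$. Then
\begin{equation}\label{gron}
\frac{d\phi}{dt}\le\frac K\tau\phi+A\tau^{-b}\qquad\Longrightarrow\qquad\phi\le A\tau^{1-b}.
\end{equation}
To see this, integrate the derivative of $\tau^K\phi$.

Let $K=C_*(M_1+1)$, where $C_*$ is a large absolute constant. Choose $N(M)$ so that
\[
q:=\frac{N-1}4\ge K+4\qquad\text{whenever }N\ge N(M).
\]
This is possible because $M_1$ depends only on $M$.

Put $\xi=Z-Y$, and let $\tau_*$ be large in terms of $U$ and $N$. Consider the largest interval $[t_0,t_1]\subset[t_0,-\tau_*]$ on which
\begin{equation}\label{boot}
\|\tu\|_{C^1}\le\frac1\tau,\qquad|\nabla\xi|\le1\ \text{ on }\{Z\in S\}.
\end{equation}
Both quantities vanish at $t_0$. We show that both inequalities are strict on $[t_0,t_1]$, which implies $t_1=-\tau_*$.

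\emph{The velocity.} By Lemma \ref{l:energy} and \eqref{gron}, applied to $\cE^{1/2}$, we have $\|\tw\|_{L^2}\le C_U\tau^{1-N}$. Since $\nabla\omega=g(Z)\nabla Z$, the second bound in \eqref{boot} gives
\begin{equation}\label{lip}
\|\nabla\omega\|_{L^\infty}\le C\e_0\le1 .
\end{equation}
Schauder estimates and interpolation now give
\begin{equation}\label{interp}
\|\tu\|_{C^1}\le C\|\tw\|_{C^{1/2}}\le C\|\tw\|_{L^2}^{1/4}\|\tw\|_{W^{1,\infty}}^{3/4}\le C_U\tau^{-q}.
\end{equation}
This improves the first bound in \eqref{boot}.

\emph{The labels.} Follow a particle for which $Z\in S$, and set
\[
F:=D_tY=r+\tu\cdot\nabla Y,\qquad\text{so that}\quad D_t\xi=-F .
\]
As long as $Y\in S'$ along the trajectory, Proposition \ref{p:approx} and \eqref{interp} give $|F|+|\nabla F|\le C_U\tau^{-q}$. Hence $|\xi|\le C_U\tau^{1-q}$. For large $\tau_*$, it follows that $Y$ never leaves $S'$.

Next consider the Jacobian
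\[
J:=\pa_yY\,\pa_xZ-\pa_xY\,\pa_yZ=\pa_yY\,\pa_x\xi-\pa_xY\,\pa_y\xi .
\]
Because $\dv u=0$, we have $D_tJ=\pa_yF\,\pa_xZ-\pa_xF\,\pa_yZ$. Therefore $|J|\le C_U\tau^{1-q}$, and
\begin{equation}\label{xix}
|\pa_x\xi|\le C_U\tau^{1-q}+\frac{2M_1}\tau|\pa_y\xi| .
\end{equation}
Finally,
\[
D_t\pa_y\xi=-\pa_yF-\pa_yu_1\,\pa_x\xi-\pa_yu_2\,\pa_y\xi,
\]
where $|\pa_yu_1|\le3$ and $|\pa_yu_2|\le(M_1+1)/\tau$. Inserting \eqref{xix}, we get
\[
|D_t\pa_y\xi|\le\frac K\tau|\pa_y\xi|+C_U\tau^{1-q}.
\]
By \eqref{gron} and \eqref{xix}, $|\nabla\xi|\le C_U\tau^{2-q}$. This improves the second bound in \eqref{boot}.

Thus $t_1=-\tau_*$. The proposition follows from \eqref{lip}, \eqref{interp} and part (iii) of Proposition \ref{p:approx}. \qed

\section{Proof of the main theorems}

Fix $\delta$ so small that the right-hand side of \eqref{close} is less than $\min(\e,\e_0/2)$. Then take $N=N(2/\delta)$, and let $U$ be the profile of Proposition \ref{p:profile}. Its triad has size $1/\delta$, and therefore also size $2/\delta$. Part (a) of Theorem \ref{mainthm} is Proposition \ref{p:linear}.

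For $\tau_0>\tau_*$, denote by $\omega^{\tau_0}$ the solution of Proposition \ref{p:diff} with $t_0=-\tau_0$, and by $u^{\tau_0}$ its velocity.

\subsection{The periodic channel}

By Proposition \ref{p:approx}, the initial vorticity $\omega^{\tau_0}(-\tau_0)$ is equimeasurable with $U'$. It differs from $U'$ by at most $C_{U,n}/\tau_0$ in $C^n$. At time $-\tau_*$, the vertical velocity has $L^2$ norm at least $a_1/\tau_*$. Taking $\tau_0=1/\sigma$ and translating time, we obtain (b).

By \eqref{lip} and \eqref{euler}, the functions $\omega^{\tau_0}$ are uniformly Lipschitz in space and time. As $\tau_0\to\infty$, a subsequence converges locally uniformly to a solution on $(-\infty,-\tau_*]$. The limit inherits the bounds of Proposition \ref{p:diff}. This proves (d).

\subsection{The infinite channel}

We regard $\omega^{\tau_0}$ as a bounded solution on $D_\infty$. For $R\ge1$, let $\omega$ be the solution on $D_\infty$ with
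\[
w(-\tau_0)=\big(1-\vartheta(|x|/R)\big)\,w_{\rm a}(-\tau_0).
\]
This perturbation is compactly supported, and
\begin{equation}\label{data}
\|w(-\tau_0)\|_{H^n}\le C_{U,n}R^{1/2}\tau_0^{-1}.
\end{equation}
The vorticity $\omega$ stays bounded by an absolute constant, and hence so does the velocity $u$.

Put $d=\omega-\omega^{\tau_0}$ and $\rho(x)=1/\cosh(x-x_0)$, with $|x_0|\le R/2$. Note that $|\rho'|\le\rho$ and $|\rho''|\le\rho$. For $\phi=Gd$ we have
\[
\int\rho|\nabla\phi|^2=\int\rho\,d\,\phi+\frac12\int\rho''\phi^2,\qquad\int\rho\,\phi^2\le\frac4{\pi^2}\int\rho\,|\pa_y\phi|^2 .
\]
It follows that
\begin{equation}\label{weighted}
\int\rho\,|u-u^{\tau_0}|^2\le C\int\rho\,d^2 .
\end{equation}
The difference $d$ solves
\[
\pa_td+u\cdot\nabla d+(u-u^{\tau_0})\cdot\nabla\omega^{\tau_0}=0 .
\]
By \eqref{lip} and \eqref{weighted}, there is an absolute constant $C'$ such that, on $[-\tau_0,-\tau_*]$,
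\[
\frac d{dt}\int\rho\,d^2\le C'\int\rho\,d^2 .
\]
Initially $d$ vanishes for $|x|\le R$, so the integral is at most $Ce^{-R/2}$. We choose $R=2(C'+1)\tau_0$. At time $-\tau_*$ we then have
\[
\int\rho\,|u-u^{\tau_0}|^2\le Ce^{-\tau_0},
\]
uniformly in $|x_0|\le R/2$.

For large $\tau_0$, the norm of $u_2(-\tau_*)$ is therefore at least $a_1/(2\tau_*)$ on each period cell contained in $\{|x|\le R/2\}$. There are at least $\tau_0/C$ such cells, and so
\[
\|u_2(-\tau_*)\|_{L^2(D_\infty)}\ge\frac{a_1}{C\tau_*}\,\tau_0^{1/2}.
\]
With $\tau_0=\sigma^{-2}$, this bound and \eqref{data} give (c). The proof of Theorem \ref{mainthm} is complete. \qed

\subsection{Proof of Theorem \ref{openthm}}

The profile $V$ is admissible, because $|p(U)|\ge3/64>1/32$ on $S$. The arguments above apply to any admissible profile with an explosive triad of order $N$ and size $2/\delta$, with period $2\pi/\kappa$. So it suffices to find such a triad for $V$, with $\kappa$ near $1$.

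For $\kappa$ near $1$ and $c$ near $c_j$, let $\mu_j(\kappa,c;V)$ be the largest eigenvalue of the operator $T_{\kappa k_j,c}$ associated with $V$. It is simple, and hence smooth in $(\kappa,c)$. Since $\supp V''\subset S$, this eigenvalue and its first derivatives depend continuously on $V\in C^2$. At $(1,c_j;U)$ we have $\mu_j=1$ and
\[
\pa_c\mu_j=-\frac{\nu_j}{\|\psi_j\|_{k_j}^2},\qquad\pa_\kappa\mu_j=-\frac{2k_j^2\|\psi_j\|_{L^2}^2}{\|\psi_j\|_{k_j}^2}.
\]
The equation $\mu_j=1$ therefore defines a speed $c_j(\kappa;V)$. At $(1;U)$ it satisfies
\[
\pa_\kappa c_j=-\frac{2k_j^2\|\psi_j\|_{L^2}^2}{\nu_j}.
\]
Since $\nu_1,\nu_2>0>\nu_3$, the function $c_1+c_2-2c_3$ has a strictly negative derivative in $\kappa$. For $V$ close to $U$, it vanishes at some $\kappa$ close to $1$. This gives the three neutral pairs required in (T1). The remaining conditions of Definition \ref{d:triad}, with $M=2/\delta$, are finitely many. Each of them holds for $U$ with room to spare, so it persists for $V$. \qed

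\section*{Appendix}

We evaluate the constant \eqref{I0}. By \eqref{green}, the relevant values of the Green functions are
\begin{gather*}
P:=G_1(0,\pm\tfrac12)=\frac{\sinh\frac12}{2\cosh1},\qquad Q:=G_1(\tfrac12,-\tfrac12)=\frac{\sinh^2\frac12}{\sinh2},\\
Q':=G_2(0,\pm\tfrac12)=\frac{\sinh1}{4\cosh2}.
\end{gather*}

At $y=c_3=0$ we have
\[
\zeta_1^0=-2P,\qquad\zeta_2^0=2P,\qquad(\psi_1^0)'=-P\coth1,\qquad(\psi_2^0)'=P\coth1 .
\]
So the term $j=3$ of \eqref{I0} equals $-4P^2(1+\coth1)$.

At $y=c_2=1/2$ we have
\[
\zeta_1^0=-Q,\qquad\zeta_3^0=-2Q',\qquad(\psi_1^0)'=-Q\coth\tfrac12,\qquad(\psi_3^0)'=-2Q'\coth1 .
\]
So the term $j=2$ equals $2QQ'(1+\coth\frac12+\coth1)$. At $y=c_1=-1/2$, the four corresponding quantities have the opposite signs, and the term $j=1$ has the same value. Altogether,
\[
\cI_0=-4P^2(1+\coth1)+4QQ'\big(1+\coth\tfrac12+\coth1\big).
\]
Now $P>0.16$, $Q<0.08$ and $Q'<0.08$. Also $\coth1>1$ and $\coth\frac12+\coth1<4$. Hence
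\[
\cI_0<-8\,(0.16)^2+20\,(0.08)^2=-0.0768<-\tfrac1{20}.
\]

\begin{thebibliography}{99}

\bibitem{AO} D. Albritton and W. S. O\.za\'nski. Linear and nonlinear instability of vortex columns. arXiv:2310.20674.

\bibitem{Arn} V. I. Arnold. On an a priori estimate in the theory of hydrodynamical stability. \emph{Amer. Math. Soc. Transl.} 79 (1969).

\bibitem{BGS} C. Bardos, Y. Guo and W. Strauss. Stable and unstable ideal plane flows. \emph{Chinese Ann. Math. Ser. B} 23 (2002).

\bibitem{Bar} E. M. Barston. On the linear stability of inviscid incompressible plane parallel flow. \emph{J. Fluid Mech.} 233 (1991).

\bibitem{BM} J. Bedrossian and N. Masmoudi. Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 122 (2015).

\bibitem{Bre} Y. Brenier. Convergence of the Vlasov--Poisson system to the incompressible Euler equations. \emph{Comm. Partial Differential Equations} 25 (2000).

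\bibitem{Cai} R. A. Cairns. The role of negative energy waves in some instabilities of parallel flows. \emph{J. Fluid Mech.} 92 (1979).

\bibitem{CL1} \'A. Castro and D. Lear. Traveling waves near Couette flow for the 2D Euler equation. \emph{Comm. Math. Phys.} 400 (2023).

\bibitem{CL} \'A. Castro and D. Lear. Time-periodic non-radial solutions near monotone vortices in linearized 2D Euler. arXiv:2512.01730.

\bibitem{Che} T. M. Cherry. Some examples of trajectories defined by differential equations of a generalised dynamical type. \emph{Trans. Cambridge Philos. Soc.} 23 (1925).

\bibitem{CA} A. D. D. Craik and J. A. Adam. `Explosive' resonant wave interactions in a three-layer fluid flow. \emph{J. Fluid Mech.} 92 (1979).

\bibitem{DM} Y. Deng and N. Masmoudi. Long-time instability of the Couette flow in low Gevrey spaces. \emph{Comm. Pure Appl. Math.} 76 (2023).

\bibitem{FSV} S. Friedlander, W. Strauss and M. Vishik. Nonlinear instability in an ideal fluid. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 14 (1997).

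\bibitem{Gal} Th. Gallay. Stability of vortices in ideal fluids: the legacy of Kelvin and Rayleigh. arXiv:1901.02815.

\bibitem{Gre} E. Grenier. On the nonlinear instability of Euler and Prandtl equations. \emph{Comm. Pure Appl. Math.} 53 (2000).

\bibitem{GL} D. Guo and X. Luo. Inviscid damping without derivatives near Couette flow. arXiv:2608.24840.

\bibitem{HIZ} S. He, S. Iyer and W. Zhao. Nonlinear inviscid damping of Couette flow with vorticity perturbations supported up to the boundary. arXiv:2610.29975.

\bibitem{HMH} M. Hirota, P. J. Morrison and Y. Hattori. Variational necessary and sufficient stability conditions for inviscid shear flow. \emph{Proc. R. Soc. A} 470 (2014).

\bibitem{HMRW} D. D. Holm, J. E. Marsden, T. Ratiu and A. Weinstein. Nonlinear stability of fluid and plasma equilibria. \emph{Phys. Rep.} 123 (1985).

\bibitem{IJ} A. D. Ionescu and H. Jia. Non-linear inviscid damping near monotonic shear flows. \emph{Acta Math.} 230 (2023).

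\bibitem{KPS} P. G. Kevrekidis, D. E. Pelinovsky and A. Saxena. When linear stability does not exclude nonlinear instability. \emph{Phys. Rev. Lett.} 114 (2015).

\bibitem{Koch} H. Koch. Transport and instability for perfect fluids. \emph{Math. Ann.} 323 (2002).

\bibitem{KH} B. F. Kraus and S. R. Hudson. Theory and discretization of ideal magnetohydrodynamic equilibria with fractal pressure profiles. \emph{Phys. Plasmas} 24 (2017).

\bibitem{Lin} Z. Lin. Nonlinear instability of ideal plane flows. \emph{Int. Math. Res. Not.} (2004).

\bibitem{LZ1} Z. Lin and C. Zeng. Inviscid dynamical structures near Couette flow. \emph{Arch. Ration. Mech. Anal.} 200 (2011).

\bibitem{LZ2} Z. Lin and C. Zeng. Unstable manifolds of Euler equations. \emph{Comm. Pure Appl. Math.} 66 (2013).

\bibitem{MP} C. Marchioro and M. Pulvirenti. Some considerations on the nonlinear stability of stationary planar Euler flows. \emph{Comm. Math. Phys.} 100 (1985).

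\bibitem{MZ} N. Masmoudi and W. Zhao. Nonlinear inviscid damping for a class of monotone shear flows in a finite channel. \emph{Ann. of Math.} 199 (2024).

\bibitem{Mer} F. Merle. Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity. \emph{Comm. Math. Phys.} 129 (1990).

\bibitem{MSY} A. Morgulis, A. Shnirelman and V. Yudovich. Loss of smoothness and inherent instability of 2D inviscid fluid flows. \emph{Comm. Partial Differential Equations} 33 (2008).

\bibitem{Mor} P. J. Morrison. Hamiltonian description of the ideal fluid. \emph{Rev. Modern Phys.} 70 (1998).

\end{thebibliography}

\end{document}
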